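\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cert}{\mathcal C}
\newcommand{\re}{\mathord{\upharpoonright}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Def}[Theorem]{Definition}
\newenvironment{Definition}{\begin{Def}\em}{\end{Def}}
\newenvironment{Proof}{\noindent{\em Proof.}}{~$\Box$\bigskip}

\title{Forcing a pantachy without $(\omega_1,\omega_1^*)$-gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a ccc forcing that adds a maximal chain in $(\R^\omega,<^*)$
with no $(\omega_1,\omega_1^*)$-gaps. Hausdorff asked in 1907 whether such a
chain exists, and it follows that his question is independent of $ZFC$. The
continuum can be any cardinal of cofinality greater than $\omega_1$, which is
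best possible. Moreover, the extension has no well-ordered chain of length
$\omega_2$ in $(\R^\omega,\le^*)$. In particular, G\"odel's two axioms on
complete scales of real sequences are jointly consistent.
\end{abstract}

\section{Introduction}

For $f,g\in\R^\omega$, write $f<^*g$ if $f(k)<g(k)$ for all but finitely many
$k$, and define $\le^*$ in the same way. A {\em pantachy} is a maximal subset
of $\R^\omega$ that is linearly ordered by $<^*$. Hausdorff \cite{H1}
introduced pantachies to give a precise meaning to du Bois-Reymond's continuum
of orders of infinity. He studied them through their cuts.

\begin{Definition}
\begin{enumerate}
\item[(a)] A {\em cut} of a linear order $L$ is a partition $(A,B)$ of $L$
with $A<B$. Either part may be empty. The {\em character} of $A$ is its
cofinality, and the character of $B$ is its coinitiality. The values $0$ and
$1$ are allowed, and count as countable.
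\item[(b)] An {\em $(\omega_1,\omega_1^*)$-gap} of $L$ is a cut in which both
parts have character $\omega_1$.
\item[(c)] An {\em $\omega_2$-chain} is a sequence
$\langle f_\xi:\xi<\omega_2\rangle$ in $\R^\omega$ such that
$f_\xi\le^*f_\eta$ and $f_\eta\not\le^*f_\xi$ whenever $\xi<\eta$.
\end{enumerate}
\end{Definition}

Hausdorff showed that no pantachy has a cut with both characters countable,
and he asked in \cite{H1} whether there is a pantachy without
$(\omega_1,\omega_1^*)$-gaps. Its existence implies
$2^{\aleph_0}=2^{\aleph_1}$, so the answer is negative under $CH$. His gap
construction \cite{H2} shows that some pantachies do have such gaps, but it
leaves the question untouched. Kanovei and Lyubetsky discuss the question as
perhaps the oldest concrete open problem in set theory (see \cite{Ka} and
\cite{KL}), and we know of no solution in the literature.

The question reappears in G\"odel's 1970 manuscript on the continuum
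\cite{G}. The last two of his four axioms ask for a pantachy, or ``complete
scale'', that has no monotone sequence of length $\omega_2$ and satisfies the
``Hausdorff continuity axiom''. The latter is taken here to mean that there
are no $(\omega_1,\omega_1^*)$-gaps. See Solovay's introductory note to
\cite{G}, and \cite{BLT}.

The closest earlier result is due to Laver \cite{L}, who showed that a
saturated linear order of size $2^{\aleph_0}>\aleph_1$ can embed in
$(\omega^\omega,<^*)$; see also \cite{BFZ}. Such an order contains
$\omega_2$-chains. In the other direction, Kunen \cite{Ku} proved that adding
Cohen reals to a model of $CH$ produces no $\omega_2$-chain. Farah \cite{F}
showed how to embed a partial order of the ground model into $\omega^\omega$
without creating unnecessary long chains. That is not enough for a pantachy,
since the forcing creates new cuts which must be filled in turn.

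We prove the following. If $CH$ holds and $\kappa=2^{\aleph_1}$, then in some
ccc extension $2^{\aleph_0}=\kappa$, there is a pantachy without
$(\omega_1,\omega_1^*)$-gaps (Theorem~\ref{pantachy}), and there is no
$\omega_2$-chain at all (Theorem~\ref{main}).

The iterands are the usual cut-filling partial orders, as in \cite{L}. Our
analysis of the extension is based on an idea of Brendle and LaBerge
\cite[Section 2]{BL}. They bound selected subfamilies of a generic family of
reals, and use mutual genericity twice to see that nothing more has happened.
First, a name that depends on few coordinates cannot bound a real added on
another coordinate. Second, if two mutually generic reals are comparable,
then a real from their common submodel lies between them, so an
$\omega_2$-chain would yield one in a model of $CH$. The first argument will
give us maximality, and the second will exclude $\omega_2$-chains. Our
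iteration does not factor as a product, because the order being embedded
depends on the generic. We therefore replace mutual genericity with a lemma
that lets us alter the generic reals on a set of coordinates and still obtain
a condition.

The order type of our pantachy will be the following order of sign sequences,
which is familiar from the surreal numbers \cite{Go}.

\begin{Definition}
A {\em sign sequence} is a function from an ordinal into $\{-,+\}$. Two sign
sequences are compared at the first place where they differ, with
$-<\mbox{undefined}<+$. Let $\Sigma$ consist of all countable sign sequences,
together with those of length $\omega_1$ that are not eventually constant.
\end{Definition}

\begin{Lemma}\label{cuts}
In every cut of $\Sigma$, one part has character $\omega_1$ and the other has
countable character.
\end{Lemma}

\begin{Proof}
Given a cut $(A,B)$, define a sign sequence $w$ of length $\omega_1$ by
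recursion: $w(\alpha)=+$ if $w\re\alpha\in A$, and $w(\alpha)=-$ if
$w\re\alpha\in B$. The segments $w\re\alpha$ with $w(\alpha)=+$ form an
increasing sequence $A'$ in $A$. Those with $w(\alpha)=-$ form a decreasing
sequence $B'$ in $B$.

Suppose that $s\in\Sigma$ is not an initial segment of $w$, and let $\alpha$
be the first place where they differ. If $w(\alpha)=+$, then
$s<w\re\alpha\in A'$. Otherwise $s>w\re\alpha\in B'$. Hence $A'$ is cofinal in
$A\setminus\{w\}$, and $B'$ is coinitial in $B\setminus\{w\}$.

If $w$ is eventually constant, then $w\notin\Sigma$ and exactly one of
$A',B'$ is uncountable, so we are done. If not, then $w\in\Sigma$, both $A'$
and $B'$ have length $\omega_1$, and $A'<w<B'$. So $w$ is the greatest element
of $A$ or the least element of $B$, and the other part has character
$\omega_1$.
\end{Proof}

The choice of $\Sigma$ is the most economical one. Indeed, $\Sigma$ embeds in
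every pantachy without $(\omega_1,\omega_1^*)$-gaps: the countable sequences
can be placed by recursion on their length, and the absence of gaps leaves
room for the others. Since $|\Sigma|=2^{\aleph_1}$, this also explains the
restriction on cardinal arithmetic.

\section{Forcing a copy of $\Sigma$}

From now on, $V$ is a model of $CH$ and $\kappa=2^{\aleph_1}$ in $V$. Thus
$\kappa^{\aleph_1}=\kappa$ and $cf(\kappa)>\omega_1$.

We define a finite support iteration
$\langle\PP_\alpha,\dot\DD_\alpha:\alpha<\kappa\rangle$ with limit
$\PP=\PP_\kappa$. At stage $\alpha$ we choose a $\PP_\alpha$-name for a sign
sequence $s_\alpha$, different from all $s_\beta$ with $\beta<\alpha$, and
then add a sequence $x_\alpha\in\Q^\omega$. Until Lemma~\ref{ccc} has been
proved, the choice of $s_\alpha$ is arbitrary. We write
$x(\alpha,k)=x_\alpha(k)$. A rational-valued function $y$ is {\em increasing
on $F$ at $k$} if $y(\beta,k)<y(\gamma,k)$ for all $\beta,\gamma\in F$ with
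$s_\beta<s_\gamma$.

In the extension by $\PP_\alpha$, let $\DD_\alpha$ be the set of triples
$(n,\sigma,E)$ such that $\sigma\in\Q^n$, $E\in[\alpha]^{<\omega}$, and $x$ is
increasing on $E$ at every $k\ge n$. Put $(n',\sigma',E')\le(n,\sigma,E)$ if
$\sigma'\supseteq\sigma$, $E'\supseteq E$, and for all $\beta\in E$ and
$n\le k<n'$,
$$
s_\beta<s_\alpha\Rightarrow x_\beta(k)<\sigma'(k)
\qquad\mbox{and}\qquad
s_\alpha<s_\beta\Rightarrow \sigma'(k)<x_\beta(k).
$$
Since $\Q$ is dense and has no endpoints, every condition has extensions with
$n$ arbitrarily large. Let $x_\alpha$ be the union of the $\sigma$'s in the
generic filter. Then $(n,\sigma,E)$ forces that $x$ is increasing on
$E\cup\{\alpha\}$ at every $k\ge n$.

An {\em array} is a function $u:F\times n\to\Q$, where
$F\in[\kappa]^{<\omega}$ and $n\in\omega$ (we regard $F$ and $n$ as part of
the array). Define $p_u$ to have support $F$, with
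$$
p_u(\alpha)=(n,\,u(\alpha,\cdot),\,F\cap\alpha)\qquad(\alpha\in F).
$$
By induction on $\alpha$, $p_u\re\alpha$ is a condition, and it forces that
$x$ is increasing on $F\cap\alpha$ at every $k\ge n$. Hence $p_u\in\PP$ for
{\em every} array $u$. It forces that $u\subseteq x$, and that $x$ is
increasing on $F$ at every $k\ge n$.

\begin{Definition}\label{certdef}
Let $c=(F,n,u,C)$, where $u:F\times n\to\Q$ is an array and
$C\subseteq F\times F$. We call $F$ the {\em support} of $c$.
\begin{enumerate}
\item[(a)] A function $y:D\times N\to\Q$, with $F\subseteq D$ and
$n\le N\le\omega$, {\em obeys} $c$ if $u\subseteq y$ and
$y(\beta,k)<y(\gamma,k)$ whenever $(\beta,\gamma)\in C$ and $n\le k<N$.
\item[(b)] We say that $c$ is a {\em certificate for} $p\in\PP$ if
\begin{enumerate}
\item[(i)] $p_v\le p$ for every array $v$ that obeys $c$; and
\item[(ii)] $p_u$ forces $s_\beta<s_\gamma$ for every $(\beta,\gamma)\in C$.
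\end{enumerate}
\item[(c)] A certificate for a sentence $\varphi$ of the forcing language is a
certificate for some condition that forces $\varphi$.
\end{enumerate}
\end{Definition}

Note that obeying $c$ is a purely combinatorial requirement. Note also that
$u$ obeys $c$, so (i) gives $p_u\le p$.

\begin{Lemma}\label{certs}
Let $\alpha\le\kappa$, $p\in\PP_\alpha$, $E\in[\alpha]^{<\omega}$, and
$m\in\omega$. Then $p$ has a certificate $(F,n,u,C)$ with
$E\subseteq F\subseteq\alpha$ and $n\ge m$.
\end{Lemma}

\begin{Proof}
We use induction on $\alpha$. For $\alpha=0$, take
$(\emptyset,m,\emptyset,\emptyset)$. The limit case is immediate, since
supports are finite.

Let $p\in\PP_{\alpha+1}$ and $E\subseteq\alpha+1$. Choose $q\le p\re\alpha$ in
$\PP_\alpha$ that decides $p(\alpha)$ to be $(n_0,\sigma_0,E_0)$ and also
decides the order of $\{s_\beta:\beta\in E_0\cup\{\alpha\}\}$. Let $C'$ be the
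resulting strict linear order on $E_0\cup\{\alpha\}$. Take a certificate
$c=(F,n,u,C)$ for $q$ with $E_0\cup(E\cap\alpha)\subseteq F\subseteq\alpha$ and
$n\ge\max\{m,n_0\}$.

The condition $p_u\le q$ forces that $u\subseteq x$ and that
$(n_0,\sigma_0,E_0)\in\DD_\alpha$. So $u(\cdot,k)$ is $C'$-increasing on $E_0$
for $n_0\le k<n$. We can therefore extend $u$ to an array $u'$ on
$(F\cup\{\alpha\})\times n$ such that $\sigma_0\subseteq u'(\alpha,\cdot)$ and
$u'(\cdot,k)$ is $C'$-increasing on $E_0\cup\{\alpha\}$ for $n_0\le k<n$. Set
$$
c'=(F\cup\{\alpha\},\,n,\,u',\,C\cup C').
$$
Clause (ii) holds for $c'$ because $p_{u'}\le p_u\le q$.

For (i), let $v:F'\times n'\to\Q$ obey $c'$. The restriction of $v$ to
$(F'\cap\alpha)\times n'$ obeys $c$, so $p_v\re\alpha\le q$. Moreover,
$p_v\re\alpha$ forces that $x$ agrees with $v$ on $E_0\times n'$. The function
$v(\cdot,k)$ is $C'$-increasing on $E_0\cup\{\alpha\}$ whenever $n_0\le k<n'$:
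for $k<n$ by the choice of $u'$, and for $k\ge n$ because $v$ obeys $c'$. Thus
$p_v\re\alpha$ forces $p_v(\alpha)\le(n_0,\sigma_0,E_0)$, and $p_v\le p$.
\end{Proof}

\begin{Lemma}\label{ccc}
Each $\PP_\alpha$, $\alpha\le\kappa$, is ccc and has a dense subset of size at
most $\kappa$. It forces that $x_\beta<^*x_\gamma$ whenever
$\beta,\gamma<\alpha$ and $s_\beta<s_\gamma$.
\end{Lemma}

\begin{Proof}
By Lemma~\ref{certs}, the conditions $p_u$ are dense, and we may require the
support of $p_u$ to contain given ordinals $\beta$ and $\gamma$. This proves
all but the ccc. Among uncountably many arrays, a delta-system argument finds
two, say $u$ and $v$, that have the same $n$ and agree on their common
domain. Then $p_{u\cup v}$ extends both $p_u$ and $p_v$.
\end{Proof}

We now specify the $s_\alpha$. By Lemma~\ref{ccc}, there are at most
$\kappa^{\aleph_1}=\kappa$ nice $\PP_\beta$-names for sign sequences of length
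at most $\omega_1$. Use bookkeeping to consider each of them at some stage
$\alpha\ge\beta$. If the name considered at stage $\alpha$ denotes an element
of $\Sigma$ that has not yet been used, let $s_\alpha$ be that element.
Otherwise let $s_\alpha$ be any unused element of $\Sigma$. There is one,
since $|\Sigma\cap V|=\kappa$.

Fix a $\PP$-generic filter $G$. From here on, $\Sigma$ is computed in $V[G]$.
Since $\PP$ is ccc and $cf(\kappa)>\omega_1$, each element of $\Sigma$ appears
at some stage before $\kappa$. So $\alpha\mapsto s_\alpha$ is a bijection from
$\kappa$ onto $\Sigma$, and
$$
L=\{x_\alpha:\alpha<\kappa\}
$$
is a $<^*$-chain isomorphic to $\Sigma$. Counting nice names shows that
$2^{\aleph_0}=2^{\aleph_1}=\kappa$ in $V[G]$.

Call a certificate $(F,n,u,C)$ {\em true} if $p_u\in G$. The next lemma
contains everything else that we need to know about $\PP$. Part (c) is our
substitute for mutual genericity.

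\begin{Lemma}\label{use}
\begin{enumerate}
\item[{\em(a)}] Let $c=(F,n,u,C)$ be a true certificate. Then $x$ is
increasing on $F$ at every $k\ge n$. Any $y:\kappa\times\omega\to\Q$ that
agrees with $x$ on $F\times n$ and is increasing on $F$ at every $k\ge n$
obeys $c$. In particular, $x$ obeys $c$.
\item[{\em(b)}] If $\varphi$ holds in $V[G]$, then it has true certificates
$(F,n,u,C)$ with $F$ containing any given finite set and $n$ arbitrarily
large. Also, for each $\varphi$ there is in $V$ a countable set
$\cert(\varphi)$ of certificates for $\varphi$, one of which is true if
$\varphi$ holds in $V[G]$.
\item[{\em(c)}] Suppose that $y:\kappa\times\omega\to\Q$ lies in $V[G]$ and
obeys certificates for $\varphi_1,\dots,\varphi_l$. Then for any
$\beta<\kappa$ and $k\in\omega$, some condition forces
$\varphi_1\wedge\dots\wedge\varphi_l$ together with $x_\beta(k)=y(\beta,k)$.
\end{enumerate}
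\end{Lemma}

\begin{Proof}
(a) This follows from the properties of $p_u$ and clause (ii) of
Definition~\ref{certdef}.

(b) By Lemma~\ref{certs}, the conditions $p_u$ that come from certificates for
$\varphi$ are dense below every condition that forces $\varphi$. This remains
so if we insist on large $F$ and $n$. To obtain $\cert(\varphi)$, take a
maximal antichain of such conditions, and one certificate for each of its
members.

(c) Restrict $y$ to a finite set $F\times n$ that contains $(\beta,k)$ and is
large enough for all $l$ certificates. The restriction is an array $v\in V$
that obeys each of them, and $p_v$ is as required.
\end{Proof}

If $\dot f$ is a name for an element of $\R^\omega$, let $S(\dot f)$ be the
union of the supports of all certificates in $\cert(\dot f(k)>r)$ and
$\cert(\dot f(k)<r)$, for $k\in\omega$ and $r\in\Q$. This is a countable
subset of $\kappa$ that belongs to $V$.

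\section{Maximality and Hausdorff's problem}

We show that no cut of $L$ can be filled. The reason is that a name involves
only countably many of the $x_\alpha$, while one side of the cut has character
$\omega_1$.

\begin{Lemma}\label{unfilled}
In $V[G]$, let $(A,B)$ be a cut of $\Sigma$. There is no $f\in\R^\omega$ such
that $x_\alpha<^*f$ whenever $s_\alpha\in A$ and $f<^*x_\alpha$ whenever
$s_\alpha\in B$.
\end{Lemma}

\begin{Proof}
Suppose that $f$ is such a sequence, with name $\dot f$, and set
$S=S(\dot f)$. By Lemma~\ref{cuts}, $A$ or $B$ has character $\omega_1$. We
assume that $B$ does; in the other case, reverse all inequalities. Choose
$\beta$ so that $s_\beta\in B$ and
$$
s_\beta<s_\gamma\quad\mbox{for all $\gamma\in S$ with $s_\gamma\in B$.}
$$
Fix $m$ such that $f(k)<x_\beta(k)$ for all $k\ge m$. Let $c=(F,n,u,C)$ be a
true certificate for the sentence ``$\dot f(k)<x_\beta(k)$ for all $k\ge m$'',
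with $\beta\in F$ and $n\ge m$. Put
\begin{eqnarray*}
I&=&\{\gamma\in F\cap S:s_\gamma\in A\},\\
J&=&\{\gamma\in F:s_\gamma\le s_\beta\mbox{, and }s_\delta<s_\gamma
\mbox{ for all }\delta\in I\}.
\end{eqnarray*}
Then $\beta\in J$. Also $J\cap S=\emptyset$. For if $\gamma\in J\cap S$, then
$\gamma\notin I$, so $s_\gamma\in B$, and $s_\gamma\le s_\beta$ contradicts the
choice of $\beta$.

Since $I$ is finite, there are $k\ge n$ and $r\in\Q$ such that $r<f(k)$ and
$x_\delta(k)<r$ for all $\delta\in I$. Define $y$ by changing $x$ only at the
points $(\gamma,k)$ with $\gamma\in J$. Choose the new values to be increasing
on $J$, greater than $x_\delta(k)$ for all $\delta\in I$, less than $r$, and
less than $x_\gamma(k)$ for all $\gamma\in J$. This is possible because $x$ is
increasing on $F$ at $k$.

If $\gamma\in F\setminus J$, then either $s_\gamma\le s_\delta$ for some
$\delta\in I$, or $s_\gamma>s_\beta$. Hence $y$ is still increasing on $F$ at
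$k$, and $y$ obeys $c$ by Lemma~\ref{use}(a). Let $d$ be a true member of
$\cert(\dot f(k)>r)$. Its support lies in $S$, and $y$ agrees with $x$ on
$S\times\omega$, so $y$ obeys $d$ as well. By Lemma~\ref{use}(c), some
condition forces
$$
r<\dot f(k)<x_\beta(k)=y(\beta,k).
$$
But $y(\beta,k)<r$.
\end{Proof}

\begin{Theorem}\label{pantachy}
In $V[G]$, $L$ is a pantachy of order type $\Sigma$. In particular, $L$ has no
$(\omega_1,\omega_1^*)$-gaps.
\end{Theorem}

\begin{Proof}
A sequence $f\notin L$ that is $<^*$-comparable with every element of $L$
would determine a cut of $\Sigma$ and contradict Lemma~\ref{unfilled}. So $L$
is maximal. Now apply Lemma~\ref{cuts} in $V[G]$.
\end{Proof}

The proof of Lemma~\ref{unfilled} used only that each cut has a part of
uncountable character. It works equally well if the iteration builds a
saturated order, so a positive answer to Hausdorff's question is also within
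reach of Laver's construction. The point of using $\Sigma$ is that it allows
us to avoid $\omega_2$-chains, as we show next.

\section{Interpolation, $\omega_2$-chains, and G\"odel's axioms}

In a product, two sets of coordinates are mutually generic over their
intersection. Here the order of $\Sigma$ relates distinct coordinates, so we
need a base set that also lies between them.

\begin{Definition}
Let $R,S,T\subseteq\Sigma$. We say that $R$ {\em separates $S$ from $T$} if
$S\cap T\subseteq R$ and some element of $R$ lies between any
$s\in S\setminus R$ and any $t\in T\setminus R$. For subsets of $\kappa$, we
use the same term through the bijection $\alpha\mapsto s_\alpha$.
\end{Definition}

If $R$ separates $S$ from $T$, then so does every superset of $R$. The
following lemma is a theorem of $ZFC$. We will use it in $V[G]$, where $CH$
fails, in place of the delta-system lemma for countable sets.

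\begin{Lemma}\label{separate}
Let $\langle S_\xi:\xi<\omega_2\rangle$ be a sequence of countable subsets of
$\Sigma$. There is an $R\subseteq\Sigma$ of size at most $\aleph_1$ such that
for every $\zeta<\omega_2$ there are $\xi,\eta$ with $\zeta<\xi<\eta<\omega_2$
for which $R$ separates $S_\xi$ from $S_\eta$.
\end{Lemma}

\begin{Proof}
For $s\in\Sigma\setminus R$, let $s[R]$ be the shortest initial segment of $s$
that is not in $R$. (It may be $s$ itself.)

\medskip
\noindent{\bf Claim:} If $R$ does not separate $S$ from $T$, then $s[R]=t[R]$
for some $s\in S\setminus R$ and $t\in T\setminus R$.

\smallskip
This is clear if $S\cap T\not\subseteq R$. Otherwise, take distinct
$s\in S\setminus R$ and $t\in T\setminus R$ with no element of $R$ between
them. Their longest common initial segment $w$ is countable, and it lies
weakly between $s$ and $t$. So $w\notin R$, and therefore $s[R]=w[R]=t[R]$.
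This proves the claim.

\medskip
Suppose that the lemma fails. For each $R$ of size at most $\aleph_1$, let
$\zeta(R)<\omega_2$ be an ordinal above which $R$ separates no pair. We define
an increasing sequence of sets $R_i$, for $i$ less than the ordinal product
$\omega_1\cdot\omega_1$. Start with $R_0=\emptyset$, take unions at limits,
and set
$$
\xi_i=\zeta(R_i)+1,\qquad
R_{i+1}=R_i\cup\{t[R_i]:t\in S_{\xi_i}\setminus R_i\}.
$$
Each $R_i$ has size at most $\aleph_1$. Fix $\eta<\omega_2$ above all the
$\xi_i$. By the claim, for each $i$ there is an $s^i\in S_\eta\setminus R_i$
with $s^i[R_i]\in R_{i+1}$.

For $s\in S_\eta$, let $I_s=\{i:s^i=s\}$. If $i<j$ are in $I_s$, then $s[R_i]$
and all its initial segments belong to $R_j$, so $s[R_j]$ is longer than
$s[R_i]$. Hence $I_s$ has order type at most $\omega_1+1$. On the other hand,
$\omega_1\cdot\omega_1$ consists of $\omega_1$ consecutive intervals of type
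$\omega_1$, and each of them meets some $I_s$ in an uncountable set. Since
$S_\eta$ is countable, one $s$ serves for two of the intervals. Then $I_s$ has
order type at least $\omega_1\cdot2$, a contradiction.
\end{Proof}

Next comes our version of the interpolation lemma of \cite{BL}. It is the only
place where we use $CH$ in $V$.

\begin{Lemma}\label{interpolate}
Let $R\in V$ be a subset of $\kappa$ of size at most $\aleph_1$. In $V[G]$
there is a family $\mathcal H$ of at most $\aleph_1$ functions from $\omega$
into $[-\infty,\infty]$ with the following property. Whenever
$f,g\in\R^\omega$ have names $\dot f,\dot g$ such that $R$ separates
$S(\dot f)$ from $S(\dot g)$, and $f\le^*g$, there is an $h\in\mathcal H$ with
$f\le^*h\le^*g$.
\end{Lemma}

\begin{Proof}
A {\em pattern} is a tuple $\pi=(D,K,\prec,N,v,\mathcal E)\in V$ in which:
\begin{itemize}
\item $D$ is a countable subset of $\kappa$, and $K\subseteq D$ is finite;
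\item $\prec$ is a linear order on $K$, and $v:K\times N\to\Q$ with
$N\in\omega$;
\item $\mathcal E$ assigns to each $k\in\omega$ and $r\in\Q$ a countable set
$\mathcal E_{k,r}$ of quadruples as in Definition~\ref{certdef}, with supports
contained in $D$.
\end{itemize}
In $V[G]$, call $y:D\times\omega\to\Q$ {\em admissible for $\pi$} if $y$
extends $v$, agrees with $x$ on $(D\cap R)\times\omega$, and is such that
$y(\cdot,j)$ is $\prec$-increasing on $K$ for all $j\ge N$. Define
$$
h_\pi(k)=\sup\{r\in\Q:\mbox{some admissible $y$ obeys some member of }
\mathcal E_{k,r}\},
$$
and let $\mathcal H$ be the set of all $h_\pi$.

The function $h_\pi$ does not change if we rename the elements of
$D\setminus R$. Working in $V$, we can rename them as elements of a fixed
countable set disjoint from $\kappa$. After this there are only
$\aleph_1^{\aleph_0}=\aleph_1$ patterns in $V$. So $|\mathcal H|\le\aleph_1$.

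Now let $f$ and $g$ be as in the statement, and write $S=S(\dot f)$ and
$T=S(\dot g)$. Fix $m$ such that $f(k)\le g(k)$ for all $k\ge m$, and let
$c=(F,n,u,C)$ be a true certificate for ``$\dot f(k)\le\dot g(k)$ for all
$k\ge m$''. For each $\beta\in(F\cap S)\setminus R$ and
$\gamma\in(F\cap T)\setminus R$, choose a $\rho\in R$ with $s_\rho$ between
$s_\beta$ and $s_\gamma$. Let $F^*$ consist of $F$ and these finitely many
$\rho$. Choose $N\ge n$ so that $x$ is increasing on $F^*$ at every $j\ge N$.
Define a pattern $\pi$ by
$$
K=F^*\cap(S\cup R),\quad D=S\cup K,\quad v=x\re(K\times N),\quad
\mathcal E_{k,r}=\cert(\dot f(k)>r),
$$
with $\beta\prec\gamma$ if and only if $s_\beta<s_\gamma$. This tuple belongs
to $V$, since $K$, $\prec$ and $v$ are finite. We show:
\begin{enumerate}
\item[(I)] $f(k)\le h_\pi(k)$ for all $k$;
\item[(II)] $h_\pi(k)\le g(k)$ for all $k\ge m$.
\end{enumerate}

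\noindent(I) The restriction of $x$ to $D\times\omega$ is admissible. For
every rational $r<f(k)$, it obeys a true member of $\mathcal E_{k,r}$.

\medskip
\noindent(II) Otherwise there are $k\ge m$, a rational $r>g(k)$, and an
admissible $y$ that obeys some $d\in\cert(\dot f(k)>r)$. Let $e$ be a true
member of $\cert(\dot g(k)<r)$. We will find a
$z:\kappa\times\omega\to\Q$ that obeys $c$, $d$ and $e$.

Let $z$ agree with $y$ on $D\times\omega$. Let it agree with $x$ elsewhere,
except at the points $(\gamma,j)$ with $\gamma\in F^*\setminus(S\cup T\cup R)$
and $j\ge N$, where it is still to be defined. Since $S\cap T\subseteq R$, we
have $D\cap T\subseteq R$. So admissibility implies that $z$ agrees with $x$
on $(T\cup R)\times\omega$. It also implies that $z$ agrees with $x$ on
$F^*\times N$.

Fix $j\ge N$. Then $z$ is increasing at $j$ on $F^*\cap(S\cup R)$, because $y$
is admissible. It is increasing at $j$ on $F^*\cap(T\cup R)$, by the choice of
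$N$. If $\beta\in(F^*\cap S)\setminus R$ and $\gamma\in(F^*\cap T)\setminus R$,
then both lie in $F$, so some $\rho\in F^*\cap R$ has $s_\rho$ between
$s_\beta$ and $s_\gamma$. Comparing each with $\rho$ shows that $z(\beta,j)$
and $z(\gamma,j)$ are in the right order. Thus $z$ is increasing at $j$ on
$F^*\cap(S\cup T\cup R)$. Choose the missing values in $\Q$ so that $z$ is
increasing at $j$ on all of $F^*$.

Now $z$ agrees with $x$ on $F\times N$, and it is increasing on $F$ at every
$j\ge n$. So $z$ obeys $c$, by Lemma~\ref{use}(a). It obeys $d$ because it
agrees with $y$ on $S\times\omega$, and it obeys $e$ because it agrees with
$x$ on $T\times\omega$. By Lemma~\ref{use}(c), some condition forces
$r<\dot f(k)\le\dot g(k)<r$, which is absurd.
\end{Proof}

\begin{Theorem}\label{main}
Assume $CH$, and let $\kappa=2^{\aleph_1}$. There is a ccc partial order that
forces:
\begin{enumerate}
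\item[{\em(1)}] $2^{\aleph_0}=2^{\aleph_1}=\kappa$;
\item[{\em(2)}] there is a pantachy without $(\omega_1,\omega_1^*)$-gaps;
\item[{\em(3)}] there is no $\omega_2$-chain in $\R^\omega$.
\end{enumerate}
\end{Theorem}

\begin{Proof}
We have proved (1) and (2) for $\PP$. Suppose that
$\langle f_\xi:\xi<\omega_2\rangle$ is an $\omega_2$-chain in $V[G]$. Choose a
name $\dot f_\xi$ for each $f_\xi$, and apply Lemma~\ref{separate} in $V[G]$
to the sets $S(\dot f_\xi)$. This gives a set $R\subseteq\kappa$ of size at
most $\aleph_1$. Since $\PP$ is ccc, we may enlarge $R$ and assume that
$R\in V$.

By recursion on $i<\omega_2$, choose ordinals $\xi_i<\eta_i$, above all those
chosen earlier, such that $R$ separates $S(\dot f_{\xi_i})$ from
$S(\dot f_{\eta_i})$. Lemma~\ref{interpolate} gives $h_i\in\mathcal H$ with
$f_{\xi_i}\le^*h_i\le^*f_{\eta_i}$. As $|\mathcal H|\le\aleph_1$, there are
$i<j$ with $h_i=h_j$. Then $f_{\xi_j}\le^*f_{\eta_i}$, although
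$\eta_i<\xi_j$. This contradicts the definition of an $\omega_2$-chain.
\end{Proof}

Replacing $f$ by $-f$ shows that the extension has no decreasing chain of
length $\omega_2$ either. So every pantachy in $V[G]$ satisfies G\"odel's
third axiom, and $L$ satisfies both the third and the fourth. By (3), we also
have $\mathfrak b=\aleph_1$ in $V[G]$.

If $GCH$ holds and $cf(\kappa)>\omega_1$, then adding $\kappa$ Cohen subsets
of $\omega_1$ preserves cofinalities and $CH$, and makes
$2^{\aleph_1}=\kappa$. Thus the continuum in Theorem~\ref{main} can be any
cardinal of cofinality greater than $\omega_1$, regular or singular. No other
value is possible, since (2) implies $2^{\aleph_0}=2^{\aleph_1}$.

\section{Questions}

G\"odel's first axiom implies $\mathfrak d=\aleph_1$. Our iteration adds Cohen
reals cofinally often, so $\mathfrak d>\aleph_1$ in $V[G]$, and we do not know
the answer to the following.

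\begin{enumerate}
\item[(1)] Is a pantachy without $(\omega_1,\omega_1^*)$-gaps consistent with
$\mathfrak d=\aleph_1$?
\end{enumerate}

Every such pantachy contains a copy of $\Sigma$. In our model the generic copy
happens to be maximal, but extending an arbitrary copy to a pantachy may
introduce gaps.

\begin{enumerate}
\item[(2)] Suppose that $\Sigma$ embeds in $(\R^\omega,<^*)$. Must there be a
pantachy without $(\omega_1,\omega_1^*)$-gaps?
\end{enumerate}

\end{document}
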